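# The dimension of the veins of the Mandelbrot set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Tiozzo's conjecture that, along every vein of the Mandelbrot set, the parameter rays landing between 0 and c have Hausdorff dimension h(c)/log 2, where h is the core entropy. More generally, we compute the dimension of the rays landing on any arc in the Mandelbrot set, as a renormalised entropy. We also prove that every arc in the Mandelbrot set through a non-real Misiurewicz parameter has Hausdorff dimension greater than 1 in the plane.

## 1. Introduction

Let $f_c(z)=z^2+c$, let $M$ be the Mandelbrot set, and let $h:M\to[0,\log2]$ be the core entropy. We write $\dim$ for Hausdorff dimension.

For $X\subset M$, let $\Theta(X)$ be the set of angles whose parameter rays land in $X$. Let $\mathrm{Bi}(X)\subset\Theta(X)$ consist of the angles whose ray shares its landing point with another ray. A *vein* is an embedded arc in $M$ starting at $0$. A *continuum* is a compact connected set with more than one point.

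### Previous results

Zakeri [Za] proved that $\dim\Theta(M\cap\mathbb R)=1$. Tiozzo [Ti1] proved that
$$\dim\Theta([0,c])=h(c)/\log 2 \tag{1}$$
for the segment $[0,c]$ of the real vein. By surgery he extended (1) to the *principal* vein of each limb of the main cardioid, and he conjectured that it holds along every vein. He states the result with the entropy of $f_c$ on its finite Hubbard tree, which equals $h(c)$ [Ti2, DS]. The accompanying identity for dynamic rays is proved in [Ti1] for all such trees.

Bruin and Schleicher [BS] estimated the dimension of biaccessible parameter angles. Jung [Ju] described the level sets of $h$. In [Ju, §5] he generalised statements on biaccessibility to pieces of $M$, and I claim no priority for that case. Continuity of $h$ is due to Tiozzo [Ti2] and Dudko–Schleicher [DS].

Kewarth [Ke] recently determined the Hölder exponent of the core entropy as a function of the angle. His estimate offers another route to the lower bound on arcs where $h$ is non-constant. We do not use it.

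To my knowledge, no proof of (1) for all veins has appeared, and no vein was known to have dimension greater than 1 in the plane.

### New results

Each hyperbolic component $W$, of period $p_W$, determines a copy $M_W\subset M$ and a tuning homeomorphism $\tau_W:M\to M_W$, with inverse $\chi_W$. We count $M$ as the copy of period 1 and call the other copies *proper*.

**Theorem A.** *Let $X\subset M$ be a continuum. If $M_W$ is the smallest copy containing $X$, then*
$$\dim \mathrm{Bi}(X)=\max_{c\in X}\frac{h(\chi_W(c))}{p_W\log 2}.$$
*If $X$ lies in infinitely many copies, then $\dim\mathrm{Bi}(X)=0$. If $X$ is an arc, the same statements hold for $\Theta(X)$.*

**Corollary A1 (Tiozzo's conjecture).** *For every arc $\gamma\subset M$ from $0$ to $c$, we have $\dim\Theta(\gamma)=h(c)/\log2$.*

**Corollary A2 (local dimension).** *Let $\gamma_1\supset\gamma_2\supset\cdots$ be arcs in $M$ shrinking to a point $c$. If infinitely many copies contain some $\gamma_n$, then $\dim\Theta(\gamma_n)\to0$. Otherwise, if $M_W$ is the smallest such copy,*
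$$\dim\Theta(\gamma_n)\to \frac{h(\chi_W(c))}{p_W\log2}.$$

**Theorem B.** *If $X\subset M\setminus\mathbb R$ is a continuum with $\dim\mathrm{Bi}(X)>0$, then $\dim X>1$. Consequently, every continuum in $M$ containing a non-real Misiurewicz parameter has dimension greater than 1.*

In particular, all principal veins except the real one have infinite length. None of these results assumes that $M$ is locally connected.

### Method

We follow the scheme by which Allaart and Kong [AK] computed the dimension of the univoque bases in an arbitrary interval. They pass to the smallest "relative entropy plateau" containing the interval, identify it with a reference parameter space by a block substitution, and read off the dimension from the renormalised entropy. Here the relative plateaus are the copies $M_W$, and the substitution is Douady's, also used in [Ti1].

The scheme needs a lower bound in the reference space. We obtain it by moving horseshoes from a Hubbard tree into the given continuum, using the holomorphic motion technique of Shishikura [Sh]. Theorem B also needs a rigidity theorem for Hubbard trees. There, the alternative "analytic, or of dimension greater than 1" is a classical idea going back to Bowen (see [MMU]), and the use of an invariant curve is modelled on Inou [In].

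## 2. Standard facts

We identify angles with numbers in $[0,1)$. A Misiurewicz parameter has *α-type* or *β-type* if the critical orbit lands on the fixed point α or β, respectively.

**(F1) Rational rays** [DH1, Mi, Sch].

(a) The parameter rays landing at a Misiurewicz parameter $a$ have the same angles as the dynamic rays of $f_a$ landing at $a$. These angles are rational and finite in number, and $a$ lies in the impression of no other parameter ray. We write $\theta^-(a)$ and $\theta^+(a)$ for the least and greatest of them.

(b) Two periodic rays land at the root of each hyperbolic component of period greater than 1. They bound an open *wake*, which does not contain $0$. For $c$ in the wake, the dynamic rays with these two angles land together. For wakes attached to the main cardioid they land at α, and every Misiurewicz parameter lies in such a wake.

(c) Suppose a rational dynamic ray lands at a repelling periodic or preperiodic point whose orbit avoids $0$. Then for nearby parameters it lands at the continuation of that point.

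**(F2) Tuning** [DH2, Do, Mi].

(a) Two copies are nested or disjoint. A composition of tuning maps is a tuning map, and the periods multiply. A parameter $c$ is Misiurewicz if and only if $\tau_W(c)$ is, and such a parameter lies in only finitely many copies. Each proper copy lies in a maximal proper copy, which is either primitive or a satellite of the main cardioid.

(b) If $M_W$ is proper, then $M\setminus M_W$ is a disjoint union of relatively open sets $D_i$ with $\overline{D_i}\subset D_i\cup\{x_i\}$ and $x_i\in M_W$. Each $\chi_W(x_i)$ is $1/4$ or has β-type, and lies in no proper copy.

(c) There are two distinct binary words of length $p_W$ whose substitution for the digits 0 and 1 defines the tuning map $\varphi_W$ on angles.

**(F3) Yoccoz's theorem and the pinched disc model** [Hu, Sch, Th, Do]. Let $\mathcal N$ consist of the rational angles and the angles lying in the image of infinitely many $\varphi_W$. Then $\dim\mathcal N=0$ (Manning; see [BS]).

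(a) For $\theta\notin\mathcal N$, the impression of the ray is a single point $L(\theta)$, which lies in only finitely many copies. Every ray whose impression contains $L(\theta)$ lands there and has its angle outside $\mathcal N$.

(b) The angles $\theta\notin\mathcal N$ with $L(\theta)\in M_W$ are exactly the angles $\varphi_W(t)$ with $t\notin\mathcal N$, and $L(\varphi_W(t))=\tau_W(L(t))$.

(c) Let $\theta\notin\mathcal N$. If another ray $\theta'$ lands at $L(\theta)$, then $\{\theta,\theta'\}$ is a limit of angle pairs of wakes containing $L(\theta)$. If no other ray lands there, then either $L(\theta)$ is on the boundary of a hyperbolic component, or it lies in wakes that meet $M$ in sets of arbitrarily small diameter. The angles landing on boundaries of hyperbolic components form a set of dimension 0 ([BuS] and tuning).

(d) Suppose $c\in M$ is not Misiurewicz and lies neither in the closed main cardioid nor in a proper copy. Then $c$ has arbitrarily small neighbourhoods (parapuzzle pieces) whose boundaries meet $M$ only in α-type parameters.

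**(F4) Core entropy** [DS, Ti1, Ti2, Ju §§3–4].

(a) The function $h$ is continuous, vanishes on the closed main cardioid, and is positive at Misiurewicz parameters. In a wake, $h$ is at least its value at the root.

(b) For a Misiurewicz parameter $b$, the angles of dynamic rays of $f_b$ that share their landing point with another ray form a set of dimension $h(b)/\log2$.

(c) The function $h$ is constant on each primitive proper copy. If $W$ is a satellite of the main cardioid, then $h\circ\tau_W=h/p_W$.

## 3. Scaling and upper bounds

**Lemma 1.** *For $Y\subset M$, we have $\dim\mathrm{Bi}(\tau_W Y)=\dim\mathrm{Bi}(Y)/p_W$.*

*Proof.* By (F3a) and (F3b), $\mathrm{Bi}(\tau_WY)\setminus\mathcal N=\varphi_W(\mathrm{Bi}(Y)\setminus\mathcal N)$. In the metric $2^{-n}$ on binary sequences, the substitution raises distances to the power $p_W$, up to bounded factors. Binary coding preserves Hausdorff dimension. ∎

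**Lemma 2.** *If $h\le s$ on $Y\subset M$, then $\dim\mathrm{Bi}(Y)\le s/\log2$.*

*Proof.* Fix $\varepsilon>0$. Let $\theta\in\mathrm{Bi}(Y)\setminus\mathcal N$, and let $\theta'$ be another angle of $L(\theta)$. By (F3a) and continuity of $h$, there is a dyadic angle between $\theta$ and $\theta'$ whose landing point $b$ satisfies $h(b)<s+\varepsilon$.

By (F3c), $\{\theta,\theta'\}$ is a limit of angle pairs of wakes containing $b$. Each of these pairs lands together for $f_b$. The Julia set of $f_b$ is locally connected, so the dynamic rays $\theta$ and $\theta'$ also land together.

There are only countably many possible $b$. By (F4b), $\mathrm{Bi}(Y)\setminus\mathcal N$ is therefore covered by countably many sets of dimension less than $(s+\varepsilon)/\log2$. ∎

**Lemma 3.** *For every arc $\gamma\subset M$, we have $\dim\Theta(\gamma)=\dim\mathrm{Bi}(\gamma)$.*

*Proof.* Let $\theta\in\Theta(\gamma)\setminus\mathrm{Bi}(\gamma)$. Discarding a set of dimension 0, we may assume by (F3c) that $L(\theta)$ lies in wakes meeting $M$ in arbitrarily small sets.

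If $L(\theta)$ were an interior point of $\gamma$, one of these wakes would contain neither endpoint of $\gamma$. Both halves of $\gamma$ would then pass through its root, which is impossible. So $L(\theta)$ is an endpoint, and this leaves at most two angles. ∎

## 4. From horseshoes to parameters

Fix a Misiurewicz parameter $a$ and write $f=f_a$. Its Julia set $J$ is a dendrite. For $S\subset J$, let $\mathrm{Ang}(S)$ be the set of angles of dynamic rays landing in $S$.

We recall the structure of the Hubbard tree $T\subset J$, the tree spanned by the critical orbit [DH1, Ju]. It contains α and has $a$ as an endpoint. Let $V$ consist of the orbit of $0$, the branch points of $T$, and α. Then $V$ is finite, $f(V)\subset V$, and $V$ cuts $T$ into closed *edges*. These form a Markov partition whose transition matrix has spectral radius $e^{h(a)}$.

A *cylinder of level $n$* is a subarc of an edge that $f^n$ maps homeomorphically onto an edge. The cylinders of level $n$ tile $T$, and their diameters tend uniformly to 0. Iterated preimages of $0$ are dense in $T$.

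An edge $e$ *leads to* an edge $e'$ if $e$ contains a cylinder of some level $n\ge1$ that maps onto $e'$. The inverse of $f^n$ on that cylinder is a *branch* $e'\to e$. The relation "leads to" is transitive.

Suppose $A\subset\operatorname{int}e$ is a compact arc, and finitely many branches $e\to e$, at least two, map $A$ onto pairwise disjoint subarcs of $A$. We call their limit Cantor set $\Lambda$ a *horseshoe in $e$*. Periodic points are dense in $\Lambda$, and the forward orbit of $\Lambda$ is compact. This orbit avoids $V$, because points of $\Lambda$ return to $\Lambda$ infinitely often.

Choose $k$ such that $x=f^k(a)$ is periodic. Let $e_0$ be the image of the level-$k$ cylinder containing $a$.

**Proposition 4.** *Let $X\subset M$ be a continuum containing $a$ and a Misiurewicz parameter $a'$ that has an angle $\theta'\notin[\theta^-(a),\theta^+(a)]$. If $e_0$ leads to $e$ and $\Lambda$ is a horseshoe in $e$, then*
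$$\dim \mathrm{Bi}(X)\ge\dim\mathrm{Ang}(\Lambda)\qquad\text{and}\qquad \dim X\ge\dim\Lambda .$$

Any two distinct Misiurewicz parameters can be labelled $a,a'$ so that the condition on angles holds: take $\theta^-(a')<\theta^-(a)$.

*Proof.* **Step 1: a hyperbolic set.** The return map of $x$ is locally injective, so it permutes the germs of edges at $x$. Hence there is a branch $g:e_0\to e_0$ fixing $x$. Let $g_0$ be the inverse of $f^k$ on the level-$k$ cylinder containing $a$, and let $g_1:e\to e_0$ be a branch. Put
$$\Lambda_i=g_0\,g^i g_1(\Lambda),\qquad i\ge0 .$$
These sets lie in the interior of the edge ending at $a$, and they converge to $a$. Preperiodic points are dense in each of them.

Let $Z$ be the forward orbit of $\{a\}\cup\bigcup_i\Lambda_i$. The set $Z_1=\{x\}\cup\bigcup_i g^ig_1(\Lambda)$ is compact. The set $Z$ is the union of the forward orbit of $\Lambda$ and finitely many images of $g_0(Z_1)$, $g(Z_1)$ and $g_1(\Lambda)$. So $Z$ is compact and forward invariant.

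Moreover $0\notin Z$, because the orbit of $a$ avoids $0$ and all other points of $Z$ avoid $V$. The critical point is non-recurrent and all cycles are repelling, so $f$ is expanding on $Z$ [Ma]. Therefore there are a disc $\Delta$ centred at $a$ and a holomorphic motion $\iota_c:Z\to\mathbb C$, $c\in\Delta$, such that $\iota_a=\mathrm{id}$, $\iota_c\circ f=f_c\circ\iota_c$, and $f_c$ is expanding on $\iota_c(Z)$ [Sh].

**Step 2: rays follow the motion.** Since $0\notin Z$, we have $a\notin f(Z)$. So the compact set $\mathrm{Ang}(f(Z))$ contains no angle of $a$. By (F1a), we may shrink $\Delta$ until it meets no parameter ray with angle in this set.

Let $y\in Z$ be preperiodic, with an angle $\theta$. No $c\in\Delta$ lies on a parameter ray of angle $2^j\theta$ with $j\ge1$. So the dynamic ray of angle $\theta$ is unbroken for all $c\in\Delta$.

Its point of potential $t\in(0,1]$ is a holomorphic function of $c$, bounded uniformly in $t$. As $t\to0$, this function tends to $\iota_c(y)$ for $c$ near $a$, by (F1c). By Vitali's theorem, the ray lands at $\iota_c(y)$ for every $c\in\Delta$.

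**Step 3: parameters in $X$.** Let $t^-<t^+$ be the angles of the wake of the main cardioid that contains $a$. The dynamic rays $t^\pm$ land at α and bound a sector containing $a$.

An interior point $y$ of the edge ending at $a$ lies in this sector and separates $a$ from α in $J$. Hence two rays landing at $y$ separate $a$ from α. Their angles satisfy
$$t^-<u(y)<\theta^-(a)\le\theta^+(a)<v(y)<t^+ . \tag{2}$$
By continuity of the landing map, $u(y)\to\theta^-(a)$ and $v(y)\to\theta^+(a)$ as $y\to a$.

Fix $\eta\in(0,1)$. For a large constant $R$ and $y\ne y'$, the function $c\mapsto\log(R/|\iota_c(y)-\iota_c(y')|)$ is positive and harmonic on $\Delta$. Harnack's inequality and Cauchy's estimate give a disc $\Delta'\Subset\Delta$ centred at $a$ and a constant $C$ such that
$$|y-y'|\le C|\iota_c(y)-\iota_c(y')|^\eta,\qquad |\iota_c(y)-\iota_{c'}(y)|\le C|c-c'| \tag{3}$$
for all $y,y'\in Z$ and $c,c'\in\Delta'$.

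The function $\iota_c(a)-c$ vanishes at $a$. It does not vanish identically, since Misiurewicz parameters are countable. By Rouché's theorem, we can fix $i$ so large that for every $y\in\Lambda_i$ there is $c(y)\in\Delta'$ with
$$\iota_{c(y)}(y)=c(y).$$
We also take $i$ large enough that $\theta'\notin[u(y),v(y)]$ for all $y\in\Lambda_i$.

Let $y\in\Lambda_i$ be preperiodic. Then $c(y)$ is a Misiurewicz parameter. By Step 2, the dynamic rays $u(y)$ and $v(y)$ land at its critical value. By (F1a), the parameter rays with these angles land at $c(y)$.

Together with $c(y)$, these two rays form a curve that separates the rays of $a$ from the ray $\theta'$. The curve meets $M$ only at $c(y)$. Since $X$ is connected and contains $a$ and $a'$, we conclude that $c(y)\in X$.

**Step 4: the planar bound.** Let $y,y'\in\Lambda_i$ be preperiodic, and put $c=c(y)$ and $c'=c(y')$. Then
$$\iota_c(y)-\iota_c(y')=(c-c')+\big(\iota_{c'}(y')-\iota_c(y')\big).$$
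By (3), $|y-y'|\le C'|c-c'|^\eta$. So $c(y)\mapsto y$ extends to an $\eta$-Hölder map from a compact subset of $X$ onto $\Lambda_i$. An iterate of $f$ maps $\Lambda_i$ onto $\Lambda$, so $\dim X\ge\eta\dim\Lambda_i\ge\eta\dim\Lambda$. Now let $\eta\to1$.

**Step 5: the angular bound.** Let $y\in\Lambda_i$ be non-preperiodic. It is not precritical either, so by Thurston's no wandering triangles theorem [Th] its only angles are $u(y)$ and $v(y)$.

Choose preperiodic points $y_n\to y$ in $\Lambda_i$. By (2) and continuity of the landing map, $u(y_n)\to u(y)$ and $v(y_n)\to v(y)$. A limit point $c$ of $c(y_n)$ therefore lies in $X$ and in the impressions of both parameter rays $u(y)$ and $v(y)$. If either angle is outside $\mathcal N$, both rays land at $c$, by (F3a).

Angles of preperiodic points are rational, so we have shown that $\mathrm{Ang}(\Lambda_i)\setminus\mathcal N\subset\mathrm{Bi}(X)$. An iterate of the doubling map sends $\mathrm{Ang}(\Lambda_i)$ onto $\mathrm{Ang}(\Lambda)$, and the bound follows. ∎

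**Corollary 5.** *If a continuum $X\subset M$ contains two α-type parameters of entropy greater than $s>0$, then $\dim\mathrm{Bi}(X)\ge s/\log2$.*

*Proof.* Label the parameters $a,a'$ as in Proposition 4. Here $x=\alpha$, so every set $f^n(e_0)$ contains α. Hence $\bigcup_{n\ge1}f^n(e_0)$ is connected and forward invariant. It contains $0$, because precritical points are dense, and so it equals $T$. Thus $e_0$ leads to every edge.

For an edge $e$, let $k_n(e)$ be the number of level-$n$ cylinders in $e$ that map onto $e$. These numbers are the diagonal entries of the powers of the transition matrix. So some edge $e$ satisfies $\limsup k_n(e)^{1/n}=e^{h(a)}$.

At least $(k_n(e)-2)/2$ of these cylinders are pairwise disjoint and lie in $\operatorname{int}e$. For a suitable $n$, they define a horseshoe $\Lambda$ on which $f^n$ is a full shift with more than $\exp(ns)$ symbols.

The compact set $\mathrm{Ang}(\Lambda)$ is invariant under multiplication by $2^n$ and has this shift as a factor. By Furstenberg's formula [Fu], its dimension is its entropy divided by $\log 2^n$, which exceeds $s/\log2$. Now apply Proposition 4. ∎

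## 5. Descent through the plateaus

**Lemma 6.** *If a continuum $X\subset M$ meets $M_W$ and is not contained in it, then $X\cap M_W$ is connected and contains one of the points $x_i$ of (F2b).*

*Proof.* Consider the indices $i$ for which $X$ meets $D_i$; there is at least one. For each of them, connectedness gives $x_i\in X$. The set $X_i=X\cap(D_i\cup\{x_i\})$ is a continuum, because it is the image of $X$ under the continuous map collapsing $M\setminus D_i$ to $x_i$.

Suppose $X\cap M_W=E\sqcup E'$, with both sets compact and non-empty. Adjoin each $X_i$ to whichever of them contains $x_i$. This partitions $X$ into two sets.

Any Hausdorff limit of distinct sets $X_i$ with $x_i\in E$ is connected and meets $E$. It lies in $X\cap M_W$, because the $D_i$ are open and disjoint. So it lies in $E$. The same holds for $E'$. Both parts of the partition are therefore closed, a contradiction. ∎

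**Proposition 7.** *Let $X\subset M$ be a continuum contained in no proper copy, and let $0<s<\max_Xh$. Then there are a copy $M_W$, possibly $M$ itself, and a continuum $Y$ with $\tau_W(Y)\subset X$, such that $Y$ contains two α-type parameters of entropy greater than $p_Ws$.*

*Proof.* We prove the statement for $s>2^{-n}\log2$ by induction on $n$. For $n=0$ it is vacuous.

Every non-empty open subset of $X$ is uncountable. So we can choose a non-Misiurewicz $c\in X$ with $h(c)>s$. This point lies outside the closed main cardioid.

*Case 1: $c$ lies in no proper copy.* The continuum $X$ meets the boundary of every sufficiently small neighbourhood of $c$. By (F3d), α-type parameters in $X$ accumulate at $c$. By continuity of $h$, we can take $M_W=M$ and $Y=X$.

*Case 2: the maximal proper copy $M_U$ containing $c$ is primitive.* By (F4c), $M_U$ has a compact neighbourhood $K$ in $M$ on which $h>s$. Let $X'$ be the component of $X\cap K$ containing $c$. By the boundary bumping theorem, $X'$ either equals $X$ or meets the relative boundary of $K$. So $X'\not\subset M_U$.

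The maximal proper copies, together with the Misiurewicz points outside them, form a countable family of disjoint compact sets. By Sierpiński's theorem, a continuum covered by such a family lies in one member. Hence $X'$ contains a non-Misiurewicz point that lies in no proper copy. This point has entropy greater than $s$, and Case 1 applies to it.

*Case 3: the maximal proper copy $M_U$ containing $c$ is a satellite, of period $q\ge2$.* By Lemma 6, $X\cap M_U$ is connected and contains some $x_i$. This point differs from $c$, since it is Misiurewicz or has entropy 0.

So $X''=\chi_U(X\cap M_U)$ is a continuum. By (F2b), it lies in no proper copy. By (F4c), $h(\chi_U(c))>qs$. Apply the induction hypothesis to $X''$ and $qs$, and compose the resulting tuning map with $\tau_U$. ∎

**Proof of Theorem A.** If $X$ lies in infinitely many copies, then $\Theta(X)\subset\mathcal N$ by (F3a). Otherwise there is a smallest copy $M_W\supset X$. By Lemma 1, we may replace $X$ by $\chi_W(X)$, and so assume that $X$ lies in no proper copy.

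Lemma 2 gives $\dim\mathrm{Bi}(X)\le\max_Xh/\log2$. Conversely, let $0<s<\max_Xh$, and take $W$ and $Y$ from Proposition 7. Lemma 1 and Corollary 5 give
$$\dim\mathrm{Bi}(X)\ge\frac{\dim\mathrm{Bi}(Y)}{p_W}\ge\frac{s}{\log2}.$$
The statement for arcs follows from Lemma 3. ∎

**Proof of Corollary A1.** Since $0\in\gamma$, the arc lies in no proper copy. So Theorem A gives $\dim\Theta(\gamma)\ge h(c)/\log2$.

Let $\theta\in\mathrm{Bi}(\gamma)\setminus\mathcal N$. By (F3a) and (F3c), $L(\theta)$ is a limit of roots of wakes containing it. The arc enters each such wake through its root and cannot leave again, so $c$ lies in the wake. By (F4a), $h(L(\theta))\le h(c)$. Lemmas 2 and 3 now give the reverse inequality. ∎

**Proof of Corollary A2.** An arc in a copy of period $p$ satisfies $\dim\Theta\le1/p$, which gives the first case. In the second case, $M_W$ is the smallest copy containing $\gamma_n$ for all large $n$. Apply Theorem A and the continuity of $h\circ\chi_W$. ∎

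## 6. Non-real Hubbard trees

We return to the notation of Section 4. Call an edge $e$ *final* if every edge to which it leads also leads back to $e$. There are finitely many edges, so every edge leads to a final edge.

**Proposition 8.** *If the Misiurewicz parameter $a$ is not real, then every final edge contains a horseshoe of dimension greater than 1.*

*Proof.* Suppose that all horseshoes in a final edge $e$ have dimension at most 1.

Call an arc *small* if its closure lies in the interior of an edge and in a round disc $D$ whose double $2D$ avoids $V$. All inverse branches of iterates of $f$ are univalent on $2D$. By Koebe's theorem, they distort ratios of distances in $D$ by a bounded factor.

**Step 1: a rectifiable arc.** Fix a small compact arc $A\subset e$. Consider finitely many branches $g_l:e\to e$ that map $A$ onto disjoint, sufficiently short subarcs of $A$. They are contractions of $A$, and they satisfy
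$$|g_l(y)-g_l(y')|\ge b_l|y-y'|,\qquad b_l=\operatorname{diam}g_l(A)/K,$$
where $K$ depends only on $A$. If $\sum b_l>1$, their horseshoe has dimension greater than 1 [Fa, Proposition 9.7]. Hence
$$\sum_l\operatorname{diam}g_l(A)\le K. \tag{4}$$

Call $y\in\operatorname{int}A$ *regular* if its orbit avoids $V$. All but countably many points of $A$ are regular. Every point of $V$ is eventually on a repelling cycle. So there is $\delta>0$ such that every regular orbit is at distance at least $\delta$ from $V$ infinitely often.

Consider the points at distance at least $\delta$ from $V$ on the edges to which $e$ leads. Cover them by finitely many small open arcs $B$ in these edges. Since $e$ is final, each $B$ contains a cylinder mapping onto $e$. Let $A_B$ be the subarc of that cylinder which maps onto $A$.

If $y$ is regular and $f^n(y)\in B$, pull $B$ back along the level-$n$ cylinder containing $y$. This gives arbitrarily short open arcs $g(B)\subset A$ around $y$. Each contains $g(A_B)$, which is the image of $A$ under a branch. By Koebe's theorem,
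$$\operatorname{diam}g(B)\le K'\operatorname{diam}g(A_B)$$
with $K'$ independent of $g$ and $B$.

Cover the regular points by such arcs of diameter less than $\varepsilon$. Cover the other points of $A$ by relatively open arcs of total diameter less than $\varepsilon$. A minimal finite subcover splits into two families of pairwise disjoint arcs. By (4), its diameters sum to at most $2KK'+\varepsilon$. So $A$ has finite length.

**Step 2: an analytic arc.** The rectifiable arc $A$ has a tangent line at some regular point $y$. Choose $n_j\to\infty$ with all $f^{n_j}(y)$ in the same arc $B$, and let $g_j$ be the corresponding inverse branches.

By Koebe's theorem, a subsequence of $(g_j-y)/\operatorname{diam}g_j(B)$ converges to a univalent map on a disc containing $B$. By tangency, this map sends $B$ into a straight line. So $B$ is a non-singular real-analytic arc.

Since $e$ is final, $B$ contains a cylinder that maps onto the edge containing $B$. So $B$ contains a repelling point $x_*$ with $f^N(x_*)=x_*$, and $f^N$ preserves the germ of $B$ at $x_*$.

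The arc $B$ also contains a point $b$ with $f^n(b)=0$ for some $n$, and $f^n$ is univalent near $b$. The image germ is an analytic arc in $T$ through $0$. Since $a$ is an endpoint of $T$, this germ is the full preimage under $f$ of the germ of $T$ at $a$. It is therefore invariant under $z\mapsto-z$.

**Step 3: a cycle of curves.** Let $\mathcal G$ be the space of irreducible germs of complex analytic curves in $\mathbb C^2$. Local normalisations make each component of $\mathcal G$ a Riemann surface, on which the coordinates $z,w$ are holomorphic functions. The map
$$F(z,w)=(z^2+a,\;w^2+\bar a)$$
acts holomorphically on $\mathcal G$. Its fibres are the orbits of the four sign changes $(z,w)\mapsto(\pm z,\pm w)$.

Each germ of the real-analytic arc $\{(z,\bar z):z\in B\}$ lies in a unique irreducible complex curve germ. These germs all belong to one component $\Gamma_0$ of $\mathcal G$. Let $\Gamma_j$ be the component containing $F^j(\Gamma_0)$, and let $Q_j:\Gamma_j\to\Gamma_{j+1}$ be the restriction of $F$. The germ over $x_*$ is fixed by $F^N$, so we can take indices modulo $N$.

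The germ over $f^j(x_*)$ is a repelling fixed point of $F^N$ on $\Gamma_j$. By the Schwarz–Pick lemma, $\Gamma_j$ is not hyperbolic. It is not compact, since $z$ and $w$ are non-constant on it. So $\Gamma_j$ is $\mathbb C$ or $\mathbb C^*$. The maps $Q_j$ have fibres of at most four points, so they are rational.

By Step 2, the involution $(z,w)\mapsto(-z,-w)$ fixes a point of $\Gamma_n$. It acts non-trivially on $\Gamma_n$, so this point is critical for $Q_n$. Non-constant rational self-maps of $\mathbb C^*$ are monomials, which have no critical points there. Hence $\Gamma_n\cong\mathbb C$. Non-constant polynomials are surjective, so every $\Gamma_j\cong\mathbb C$, and every $Q_j$ is a polynomial.

The sign changes preserving $\Gamma_j$ act on it by affine maps of order at most 2. A finite affine group contains at most one involution. So $\deg Q_j\le2$.

Let $z_j$ and $w_j$ be the coordinate functions on $\Gamma_j$. They are entire and satisfy
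$$z_{j+1}\circ Q_j=f_a\circ z_j,\qquad w_{j+1}\circ Q_j=f_{\bar a}\circ w_j . \tag{5}$$

We claim that they are polynomials. Let $Q=F^N|_{\Gamma_j}$, which has degree at least 2, and let $G$ be the Green function of $f_a$. By (5), $G\circ z_j$ is constant on the fibres of every iterate of $Q$. On a high equipotential of $Q$, the union of these fibres through a given point is dense. So $G\circ z_j$ is constant on each high equipotential.

By the maximum principle and Liouville's theorem, these constants tend to infinity. Thus $z_j$ is proper, and hence a polynomial. The same argument applies to $w_j$.

Comparing degrees around the cycle in (5) gives $\prod_j\deg Q_j=2^N$. So every $Q_j$ is quadratic, and all the $z_j$ have the same degree $d$. Choose the coordinate $t$ on each $\Gamma_j$ so that $Q_j(t)=\kappa_jt^2+\mu_j$.

**Step 4: solving (5).** By (5), $z_j^2$ is even. So $z_j$ is even or odd according to the parity of $d$.

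If $d$ is even, write $z_j=\tilde z_{j+1}\circ Q_j$. Then (5) gives $f_a\circ\tilde z_{j+1}=z_{j+1}=\tilde z_{j+2}\circ Q_{j+1}$. So the $\tilde z_j$ solve the same equations and have degree $d/2$. Repeating this, we may assume that all $z_j$ are odd, and likewise all $w_j$.

Suppose $d>1$, and let $C_j$ be the set of critical values of $z_j$. Differentiating (5) gives
$$\kappa_j\,z_{j+1}'(Q_j(t))=\frac{z_j(t)}{t}\,z_j'(t).$$
The polynomial $z_j(t)/t$ has a zero, so $C_{j+1}=f_a(C_j\cup\{0\})$. Also $C_j=-C_j$, because $z_j$ is odd.

Let $2m_j$ be the number of non-zero elements of $C_j$. Then $m_j\ge1$, since $a\in C_j$. Moreover
$$2m_{j+1}\le\#C_{j+1}=m_j+1 .$$
Choosing $j$ so that $m_{j+1}$ is maximal shows that all $m_j$ equal 1. Hence $C_j=\{a,-a\}$ for all $j$, and so $f_a(a)=\pm a$. This gives $a\in\{0,-2\}$, which is impossible.

So every $z_j$ is a non-zero multiple of $t$, and in the same way so is every $w_j$. Write $w_j=\omega_jz_j$. Then (5) gives the polynomial identity
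$$\omega_{j+1}(\zeta^2+a)=\omega_j^2\zeta^2+\bar a .$$
Thus $\omega_j=\bar a/a$ and $\omega_{j+1}=\omega_j^2$ for all $j$. It follows that $\bar a=a$, a contradiction. ∎

**Proof of Theorem B.** Let $X\subset M\setminus\mathbb R$ be a continuum with $\dim\mathrm{Bi}(X)>0$. By Theorem A, there is a smallest copy $M_W\supset X$, and $h$ is somewhere positive on $\chi_W(X)$. By Proposition 7 and (F2a), $X$ contains two Misiurewicz parameters. Label them $a,a'$ as in Proposition 4.

In the Hubbard tree of $a$, the edge $e_0$ leads to a final edge. Since $a$ is not real, Proposition 8 gives a horseshoe $\Lambda$ in that edge with $\dim\Lambda>1$. Proposition 4 then gives $\dim X>1$.

Finally, let a continuum in $M$ contain a non-real Misiurewicz parameter $b$. By boundary bumping, it has a subcontinuum $X\ni b$ disjoint from $\mathbb R$. By (F2a), there is a smallest copy $M_W\supset X$, and $\chi_W(b)$ is Misiurewicz. This parameter has positive entropy, so $\dim\mathrm{Bi}(X)>0$ by Theorem A. The first part now applies. ∎
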